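\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Dom}{\mathsf{D}}
\newcommand{\Nul}{\mathsf{N}}
\newcommand{\Ran}{\mathsf{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}

\title{Hodge-Dirac, Hodge-Laplacian and Maxwell operators\\
on linearly locally contractible manifolds and fractal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

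\begin{document}
\maketitle

\begin{abstract}
We study perturbed Hodge-Dirac operators $D_A=d+A^{-1}\delta A$, with bounded measurable accretive coefficients, on forms of all degrees over a closed $n$-manifold. Only two quantitative assumptions are made: a ball of radius $r$ has measure comparable to $r^n$, and small balls contract inside proportionally larger ones. We construct potentials for $d$ with kernel $O(\dist^{1-n})$, which extends Semmes' Poincar\'e inequality from functions to forms. We then prove that $D_A$ satisfies quadratic estimates, which solves the Kato square root problem for differential forms on these manifolds. The Hodge decomposition and the functional calculus extend to $L^p$ for $p$ near $2$. No constant depends on charts, curvature or injectivity radius.

The results apply to bounded weakly Lipschitz domains and to quasiballs, whose boundaries may be fractal. They also give a lower bound for the positive spectrum of the Hodge-Laplacian, in every degree, in terms of the dimension, a lower bound on sectional curvature, a lower bound on volume and an upper bound on diameter.
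\end{abstract}

\section{Introduction}

Our aim is a first order theory of differential forms on spaces which have no useful charts and no curvature bound. The starting point is the work of McIntosh and Monniaux \cite{MM18}. They showed that the $L^p$ theory of the Hodge-Dirac operator on a bounded domain can be deduced from potential maps, that is, from right inverses of $d$ with good mapping properties. Their potentials are assembled from finitely many bilipschitz images of a ball. For rough coefficients, where the Kato square root problem enters, they need a strongly Lipschitz domain, which they deform into a smooth one. We show that potentials exist for topological reasons, and that they also lead to a solution of the Kato problem.

We work on a closed oriented $n$-manifold $M$ with a distance such that, for some $C_0\ge1$ and all $x\in M$,
\begin{gather}
C_0^{-1}r^n\le|B(x,r)|\le C_0r^n\quad\text{for }0<r\le\diam M,\tag{AR}\label{AR}\\
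B(x,r)\text{ contracts to a point in }B(x,C_0r)\quad\text{for }0<r\le\diam M/C_0.\tag{LC}\label{LC}
\end{gather}
The distance is Riemannian outside a closed null set, but no bound on this Riemannian structure is assumed. We call such an $M$ {\tt admissible}, and we call a bounded domain of $\R^n$ admissible when its double is.

Let $d$ be the exterior derivative, let $\delta=d^*$, and let $A$ be a bounded measurable field of endomorphisms of the exterior algebra with $\operatorname{Re}A\ge\kappa>0$. Put $\delta_A=A^{-1}\delta A$ and $D_A=d+\delta_A$. We prove the following, with constants depending only on $n$, $C_0$, $\kappa$ and $\|A\|_\infty$.
\begin{itemize}
\item On its range, $d$ has a right inverse whose kernel is bounded by a multiple of $\dist(x,y)^{1-n}$. There is a local homotopy formula at every scale (Theorem~\ref{thm:pot}).
\item The operator $D_A$ satisfies quadratic estimates and has a bounded holomorphic functional calculus in $L^2$ (Theorem~\ref{thm:main}). In particular $\|\sqrt{\delta Ad}\,u\|_2\approx\|du\|_2$ for forms $u$ of any degree (Corollary~\ref{cor:kato}).
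\item The Hodge projections and the functional calculus of $D_A$ are bounded in $L^p$ for $p$ in an interval around $2$ (Theorem~\ref{thm:Lp}).
\item The last two points hold on admissible domains, with tangential or normal boundary conditions (Corollary~\ref{cor:dom}). This extends \cite[Theorem~6.1]{MM18}, for $p$ near $2$, from strongly Lipschitz domains to weakly Lipschitz domains and quasiballs.
\item The $m$-th positive eigenvalue of the Hodge-Laplacian is at least $c\,m^{2/n}(\diam M)^{-2}$. This holds uniformly over closed Riemannian $n$-manifolds with $\sec\ge-1$, $\operatorname{vol}\ge v$ and $\diam\le D_0$ (Corollary~\ref{cor:eig}).
\end{itemize}

For functions, the Poincar\'e inequality under \eqref{AR} and \eqref{LC} is Semmes' theorem \cite{Se}. The eigenvalue bound for forms was obtained by Colbois and Courtois \cite{CC} under a two-sided bound on sectional curvature. The case of a lower bound alone is a question discussed by Lott \cite{Lo}. Honda and Mondino \cite{HM} treat $1$-forms in dimension four under a two-sided Ricci bound.

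The Kato problem on $\R^n$ was solved in \cite{AHLMT}. Axelsson, Keith and McIntosh \cite{AKM} treated Hodge-Dirac operators on $\R^n$ and on smooth compact manifolds, and further manifolds are considered in \cite{BM,Ba,AMR,BR}. These works use coordinates or curvature bounds to control full derivatives by the unperturbed operator. The results on rough domains in \cite{BEH,BHSTW} concern operators in divergence form. They do not cover $\operatorname{curl}A\operatorname{curl}$ or other operators on forms of positive degree.

The proofs depend on two constructions.
\begin{itemize}
\item The potentials come from a bounded, local form of Poincar\'e duality, applied at all scales at once. We combine Whitney forms \cite{Wh} with the method of acyclic carriers, in the spirit of the coarse duality of Kapovich and Kleiner \cite{KK}.
\item The constant forms of $\R^n$ are replaced by their pullbacks under Lipschitz maps which are bilipschitz on large sets. Such maps exist by a theorem of G.\,C.~David \cite{Da}. We show that closed forms are weakly close to these pullbacks, with square summable errors. This is an analogue of Dorronsoro's theorem \cite{Do}, and it allows us to run the stopping time argument of \cite{AHLMT}.
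\end{itemize}
We do not determine the optimal interval of exponents $p$. Nor do we treat non-compact manifolds, or domains whose doubles are not manifolds.

\section{Setting}

\subsection{Notation}

Throughout, $n\ge2$. We write $|E|$ for $n$-dimensional Hausdorff measure, $\langle u\rangle_E$ for the mean of $u$ over $E$, and $\|u\|_E$ for the norm in $L^2(E)$. Implicit constants depend only on $n$, $C_0$, $\kappa$ and $\|A\|_\infty$. The domain, null space and range of an operator in $L^p$ are denoted by $\Dom^p$, $\Nul^p$ and $\Ran^p$, and the index is dropped when $p=2$. We put $r_j=2^{-j}$ and $p_0=2n/(n+1)$.

\subsection{Admissible manifolds and domains}

\begin{definition}
A compact metric space $M$ is {\tt admissible} if it is a connected oriented topological $n$-manifold without boundary, satisfies \eqref{AR} and \eqref{LC}, and has an open subset $M_0$ of full measure which is locally isometric to a smooth Riemannian manifold. Unless stated otherwise, we rescale so that $\diam M=1$.
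\end{definition}

\begin{example}\label{ex:sec}
A closed connected oriented Riemannian $n$-manifold with $\sec\ge-1$, $\operatorname{vol}\ge v$ and $\diam\le D_0$ is admissible with $C_0=C_0(n,v,D_0)$. Here \eqref{AR} is Bishop--Gromov comparison, and \eqref{LC} is due to Grove and Petersen \cite{GP}.
\end{example}

\begin{definition}
The {\tt double} of a bounded domain $\Omega\subset\R^n$ consists of two copies of $\overline\Omega$ glued along $\partial\Omega$. The distance is $|x-y|$ within one copy, and $\inf_{z\in\partial\Omega}(|x-z|+|z-y|)$ between the copies. We say that $\Omega$ is {\tt admissible} if $|\partial\Omega|=0$ and its double is admissible.
\end{definition}

\begin{example}
A bounded weakly Lipschitz domain is admissible, because its double is compact and locally bilipschitz to $\R^n$.

So is a {\tt quasiball} $\Omega=F(\mathbb B)$, where $\mathbb B$ is the unit ball and $F$ is a quasiconformal map of $\R^n$. Indeed $F$ is quasisymmetric and preserves null sets, which gives $|\partial\Omega|=0$ and \eqref{AR}. For $z\in\partial\Omega$ and small $r$, quasisymmetry also gives a ball $B'$ centred at $F^{-1}(z)$ with
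$$\overline\Omega\cap B(z,r)\subset F(\overline{\mathbb B}\cap B')\subset B(z,Cr).$$
The double of the middle set is an open $n$-cell, and \eqref{LC} follows. The von Koch snowflake is an example.
\end{example}

\subsection{Differential forms}

Forms are complex valued, may have mixed degree, and are defined a.e.\ on $M_0$. The integral of a form is that of its part of degree $n$. A {\tt Lipschitz form} is a finite sum of terms $g_0\,dg_1\wedge\dots\wedge dg_k$, with each $g_i$ Lipschitz on $M$. The derivative of such a term is $dg_0\wedge\dots\wedge dg_k$.

Let $\Sigma$ be a finite simplicial complex. Cochains on $\Sigma$ are alternating, and $\partial^*$ is the coboundary. A {\tt partition} $\lambda=(\lambda_v)$ is a Lipschitz partition of unity on $M$, indexed by the vertices, such that $\{v:\lambda_v(x)>0\}$ is a simplex for every $x$. It defines a map $M\to|\Sigma|$. The {\tt Whitney form} of a $k$-cochain $c$ is
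$$W_\lambda c=\sum_{v_0,\dots,v_k}c(v_0,\dots,v_k)\,\lambda_{v_0}\,d\lambda_{v_1}\wedge\dots\wedge d\lambda_{v_k},$$
and $dW_\lambda=W_\lambda\partial^*$. Suppose that $\lambda_\tau=(1-\tau)\lambda+\tau\lambda'$ is a partition for all $\tau\in[0,1]$. Cartan's formula on $M\times[0,1]$ then gives
\begin{equation}\label{prism}
W_{\lambda'}-W_\lambda=dH+H\partial^*,\qquad Hc=\int_0^1\partial_\tau\lrcorner\,W_{\lambda_\tau}c\;d\tau.
\end{equation}
Each term of the Lipschitz form $Hc$ contains $k-1$ differentials.

The next lemma is standard on smooth manifolds. For metric manifolds, compare \cite{BMW}. A proof is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:stokes}
For every Lipschitz form $g$ we have $\int dg=0$. For every $n$-cocycle $c$ we have $\int W_\lambda c=\langle c,\lambda_*[M]\rangle$.
\end{lemma}

Let $1<p<\infty$. A $k$-form $u\in L^p$ belongs to $\Dom^p(d)$, with $du=v\in L^p$, if
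$$\int v\wedge g=(-1)^{k+1}\int u\wedge dg\quad\text{for all Lipschitz $(n-k-1)$-forms }g.$$
This operator is closed and $d^2=0$. By Lemma~\ref{lem:stokes} its domain contains the Lipschitz forms, which are dense in $L^p$. The product rule $d(\chi u)=\chi\,du+d\chi\wedge u$ holds for Lipschitz functions $\chi$. A {\tt closed form} is an element of $\Nul(d)$.

\subsection{Bisectoriality and functional calculus}

Let $S_\mu$ be the closed double sector of angle $\mu<\pi/2$ around $\R$. An operator $\Pi$ is {\tt bisectorial} of angle $\omega$ if $(1+z\Pi)^{-1}$ is uniformly bounded for $z\notin S_\mu$, for each $\mu>\omega$. We use McIntosh's theorem \cite{Mc}; see also \cite{AKM}. Suppose that a bisectorial operator $\Pi$ in a Hilbert space and its adjoint both satisfy
\begin{equation}\label{upper}
\int_0^\infty\|t\Pi(1+t^2\Pi^2)^{-1}f\|^2\,\frac{dt}t\lesssim\|f\|^2.
\end{equation}
Then the reverse inequality holds on $\overline{\Ran(\Pi)}$, and $\|F(\Pi)\|\le C_\mu\|F\|_\infty$ for bounded holomorphic $F$ on the interior of $S_\mu$. Moreover $\Dom(\sqrt{\Pi^2})=\Dom(\Pi)$, with $\|\sqrt{\Pi^2}u\|\approx\|\Pi u\|$.

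\section{Potential operators on admissible manifolds}

Given a constant $C_1$, we call $g=g_0\,dg_1\wedge\dots\wedge dg_m$ {\tt elementary at scale $r$ near $x$} if the $g_i$ are real, $g_0$ is supported in $B(x,C_1r)$, and
$$|g_0|\le1,\qquad\Lip g_0\le1/r,\qquad\Lip g_i\le1\quad(i\ge1).$$

\begin{theorem}\label{thm:pot}
Let $M$ be admissible. There are constants $j_0,C_1\lesssim1$ and integral operators $T$, $S_j$, $K_j$ $(j\ge j_0)$ with the following properties.
\begin{enumerate}[(i)]
\item The kernels of $S_j$ and $K_j$ vanish for $\dist(x,y)>C_1r_j$. They are bounded by multiples of $r_j^{-n}$ and $\dist(x,y)^{1-n}$ respectively.
\item $S_j$ takes values in the Lipschitz forms, has rank $\lesssim r_j^{-n}$, and satisfies $S_j1=1$ and
\begin{equation}\label{Sj}
|S_jf(x)|\lesssim r_j^{-n}\sup\Bigl\{\Bigl|\int f\wedge g\Bigr|:g\text{ elementary at scale $r_j$ near }x\Bigr\}.
\end{equation}
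\item For $1<p<\infty$ and $u\in\Dom^p(d)$, we have $K_ju\in\Dom^p(d)$ and
\begin{equation}\label{hom}
u=dK_ju+K_jdu+S_ju,\qquad dS_ju=S_jdu.
\end{equation}
\item The kernel of $T$ is $O(\dist(x,y)^{1-n})$, and $dTf=f$ for all $f\in\Ran^p(d)$.
\end{enumerate}
\end{theorem}

Thus $\Ran^p(d)$ is closed and has finite codimension in $\Nul^p(d)$. By fractional integration, $T$ maps $L^p$ to $L^{np/(n-p)}$ for $1<p<n$. By Young's inequality,
\begin{equation}\label{young}
\|K_jf\|_q+r_j\|S_jf\|_q\lesssim r_j^{1-n(\frac1p-\frac1q)}\|f\|_p\qquad\text{if }0\le\tfrac1p-\tfrac1q<\tfrac1n,
\end{equation}
where the constant also depends on $p$ and $q$. By (i), this estimate localises.

The topological input is a lemma on Rips complexes. For a finite set $Y\subset M$, let $\cR(Y,s)$ be the complex whose simplices are the subsets of $Y$ of diameter less than $s$. A cochain is {\tt supported} in a ball if it vanishes on every simplex having a vertex outside that ball.

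Suppose that $Y$ is $s/8$-dense. Choose $\pi:M\to Y$ which fixes $Y$ and moves points by at most $s/8$. Applying $\pi$ to vertices gives a chain map $\pi_*$ from singular simplices of diameter less than $s/2$ to $\cR(Y,s)$. For an $n$-cocycle $c$, put
$$\langle c,[M]\rangle=\langle c,\pi_*[M]\rangle.$$
This number does not depend on $\pi$, and it is unchanged by restriction to a subcomplex of the same kind. It equals $\langle c,\mu_*[M]\rangle$ for any partition $\mu$ with $\mu_y=0$ outside $B(y,s/8)$. The reason is that all these chain maps carry a singular simplex into the simplex spanned by the points of $Y$ within distance $s/8$ of it.

\begin{lemma}\label{lem:top}
There is a constant $C_2=C_2(n,C_0)$ with the following property. Let $x\in M$, let $0<s\le r\le1/C_2$, and let $Y$ be finite and $s/(8C_2)$-dense.
\begin{enumerate}[(i)]
\item There is an $n$-cocycle $c$ on $\cR(Y,s/C_2)$, supported in $B(x,s)$, with $\langle c,[M]\rangle=1$ and $\|c\|_\infty\le C$.
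\item Let $c$ be an $m$-cocycle on $\cR(Y,s)$ supported in $B(x,r)$, where $0\le m\le n$. If $m=n$, assume that $\langle c,[M]\rangle=0$. Then $c=\partial^*b$ on $\cR(Y,s/C_2)$, where $b$ is supported in $B(x,C_2r)$ and $\|b\|_\infty\le C\|c\|_\infty$. For $m=0$ this means that $c=0$.
\end{enumerate}
Here $C$ depends only on $n$ and on the number of points of $Y\cap B(x,2C_2r)$.
\end{lemma}

The proof is deferred to Appendix~\ref{app}.

\begin{proof}[Proof of Theorem~\ref{thm:pot}]
{\tt Step 1:} \emph{One complex for all scales.}
Choose maximal $r_j$-separated sets $X_j\subset X_{j+1}$. Choose partitions of unity $\lambda^j=(\lambda^j_z)_{z\in X_j}$ with $\lambda^j_z=0$ outside $B(z,2r_j)$ and $\Lip\lambda^j_z\lesssim1/r_j$.

Let $\Sigma$ have the vertices $(z,j)$ with $z\in X_j$ and $j\ge j_0$. A set $\sigma$ of vertices is a simplex if its indices $j$ differ by at most one and its functions $\lambda^j_z$ are all positive at some point $x_\sigma$. The smallest index is the {\tt level} of $\sigma$. By \eqref{AR}, each vertex lies in a bounded number of simplices.

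\smallskip\noindent
{\tt Step 2:} \emph{Dual cochains.}
Put $s_0=1/C_2$, $\rho_0=1$, and
$$s_k=s_{k-1}/(2C_2),\qquad\rho_k=C_2(\rho_{k-1}+4).$$
Fix $N$ with $2^{-N}\le s_{n+1}/100$, and $j_0$ with $\rho_{n+1}r_{j_0}\le1/C_2$. To each oriented $k$-simplex $\sigma$ of level $j$, with $k\le n$, we attach an $(n-k)$-cochain $c_\sigma$ on $\cR(X_{j+N},s_kr_j)$. It will be supported in $B(x_\sigma,\rho_kr_j)$ and satisfy $\|c_\sigma\|_\infty\lesssim1$. Extending $\sigma\mapsto c_\sigma$ linearly to chains, we require
\begin{equation}\label{dual}
\begin{aligned}
&\partial^*c_\sigma=0\ \text{ and }\ \langle c_\sigma,[M]\rangle=1&&\text{if }k=0,\\
&\partial^*c_\sigma=c_{\partial\sigma}&&\text{if }1\le k\le n,\\
&c_{\partial\sigma}=0&&\text{if }k=n+1.
\end{aligned}
\end{equation}

For $k=0$, use Lemma~\ref{lem:top}(i). Let $k\ge1$. The faces of $\sigma$ have level $j$ or $j+1$. Hence $c_{\partial\sigma}$ is defined on $\cR(X_{j+N},s_{k-1}r_j/2)$ and is supported in $B(x_\sigma,(\rho_{k-1}+4)r_j)$. It is a cocycle, because $\partial\partial\sigma=0$, and its pairing with $[M]$ vanishes when $k=1$. Lemma~\ref{lem:top}(ii) now provides $c_\sigma$ if $k\le n$, and shows that $c_{\partial\sigma}=0$ if $k=n+1$. The number of net points involved is bounded by \eqref{AR}, so the bounds do not depend on $j$.

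\smallskip\noindent
{\tt Step 3:} \emph{Comparison of consecutive scales.}
Fix $j$, and consider the part of $\Sigma$ with indices $j$ and $j+1$. All its cochains $c_\sigma$ restrict to $\cR(X_{j+N},s_{n+1}r_{j+1})$. On this Rips complex, $\mu=\lambda^{j+N-1}$, $\mu'=\lambda^{j+N}$ and their convex combinations are partitions. Let $H'$ be the homotopy \eqref{prism} for $\mu,\mu'$, and let $H$ be the homotopy for $\lambda^j,\lambda^{j+1}$ on $\Sigma$.

Put $\epsilon_0=1$ and $\epsilon_{k+1}=(-1)^{k+1}\epsilon_k$. For a $k$-form $f$, define a $k$-cochain and a $(k-1)$-cochain on $\Sigma$ by
$$(I_\mu f)(\sigma)=\epsilon_k\int f\wedge W_\mu c_\sigma,\qquad(Gf)(\tau)=\epsilon_k\int f\wedge H'c_\tau.$$
By \eqref{prism}, \eqref{dual} and the definition of $d$, we have on $\Dom^p(d)$
$$\partial^*I_\mu=I_\mu d,\qquad\partial^*I_{\mu'}=I_{\mu'}d,\qquad I_{\mu'}-I_\mu=\partial^*G+Gd.$$
Set $S_j=W_{\lambda^j}I_\mu$, so that $S_{j+1}=W_{\lambda^{j+1}}I_{\mu'}$. Then $S_j$ commutes with $d$, and
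\begin{equation}\label{tele}
S_{j+1}-S_j=dk_j+k_jd,\qquad k_j=HI_{\mu'}+W_{\lambda^j}G.
\end{equation}
Each differential of a partition function is $O(1/r_j)$. The kernel of $S_j$ contains $n$ of them, and the kernel of $k_j$ contains $n-1$. These kernels are therefore $O(r_j^{-n})$ and $O(r_j^{1-n})$, and they vanish for $\dist(x,y)>C_1r_j$. The rank bound and \eqref{Sj} can be read off from the formula for $S_j$. Lemma~\ref{lem:stokes} and \eqref{dual} give $S_j1=1$.

\smallskip\noindent
{\tt Step 4:} \emph{$S_jf\to f$ weakly in $L^p$.}
The operators $S_j$ are uniformly bounded, and $\|[S_j,g]\|\lesssim r_j\Lip g$ for a Lipschitz function $g$. Since $S_j1=1$, the claim holds for Lipschitz functions.

Suppose it holds for a Lipschitz form $\alpha$. Then $dS_j\alpha=S_jd\alpha$ is bounded in $L^p$, so it converges weakly to $d\alpha$. Hence $S_j(g\,d\alpha)=g\,S_jd\alpha+O(r_j)$ converges weakly to $g\,d\alpha$. Induction on the degree and density prove the claim.

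Now put $K_j=\sum_{i\ge j}k_i$. Summing \eqref{tele} and using that $d$ is closed gives (i) and (iii).

\smallskip\noindent
{\tt Step 5:} \emph{The global potential.}
The part of $\Sigma$ with index $j_0$ has boundedly many vertices. Its coboundary therefore has a linear right inverse $\partial^\dagger$ on its range, with norm $\lesssim1$. We extend $\partial^\dagger$ by zero on the orthogonal complement. Take $j=j_0$. If $f=du$, then $I_\mu f=\partial^*I_\mu u$, and so $S_jf=dW_{\lambda^j}\partial^\dagger I_\mu f$. Thus $T=K_j+W_{\lambda^j}\partial^\dagger I_\mu$ satisfies (iv).
\end{proof}

\section{Hodge-Dirac operators}

By Step 4 above and \eqref{hom}, the Lipschitz forms are a core for $d$. Hence $\delta:=d^*$ equals $\pm\star d\,\star$ in each degree. With suitable signs, the Hodge star gives a pointwise unitary operator $U$ with $U\delta=dU$ and $Ud=\delta U$.

The {\tt Hodge-Dirac operator} $D=d+\delta$ is self-adjoint, and $\|[D,\chi]\|\le\Lip\chi$ for real Lipschitz $\chi$. Consequently $e^{isD}$ enlarges supports by at most $|s|$; see \cite{McM}.

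Let $A$ be as in the introduction, and let $\Dom(D_A)=\Dom(d)\cap\Dom(\delta A)$. We recall some Hilbert space facts from \cite[Sections~2 and~4]{AKM}. The operator $D_A$ is bisectorial, of an angle $\omega<\pi/2$ determined by $\kappa$ and $\|A\|_\infty$. There is a {\tt Hodge decomposition}
$$L^2=\Ran(d)\oplus\Ran(\delta_A)\oplus\Nul(D_A),$$
with $\Nul(d)=\Ran(d)\oplus\Nul(D_A)$ and $\Nul(\delta_A)=\Ran(\delta_A)\oplus\Nul(D_A)$. The ranges are closed by Theorem~\ref{thm:pot}. We write $\cP$ and $\cP'$ for the bounded projections onto $\Ran(d)$ and $\Ran(\delta_A)$. They commute with $D_A^2$, and $du=D_A\cP'u$ for $u\in\Dom(d)$. Put
$$P_t=(1+t^2D_A^2)^{-1},\qquad\Theta_t=tD_AP_t.$$
For a closed form $f$ we have $\Theta_tf\in\Ran(\delta_A)$, and therefore
\begin{equation}\label{PT}
f-P_tf=t\,d\Theta_tf.
\end{equation}

\begin{remark}\label{rem:sym}
The operators $(UA)D_A(UA)^{-1}$ and $UD_A^*U^{-1}$ are again of the form $D_{A'}$, with $A'$ bounded and accretive. The first similarity carries $\Ran(\delta_A)$ to $\Ran(d)$. A statement proved on $\Ran(d)$ for all $A$ therefore has counterparts on $\Ran(\delta_A)$ and for $D_A^*$.
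\end{remark}

The following off-diagonal bounds are proved as in \cite[Proposition~5.2]{MM18}.

\begin{lemma}\label{lem:od}
Let $\Xi$ be $P_t$, $\Theta_t$, or $(1+zD_A)^{-1}$ with $|z|=t$ and $z\notin S_\mu$, where $\mu>\omega$ is fixed. If $g\in L^2$ and $u\in\Dom(d)$ vanish outside a set $F$, then
$$\|\Xi(g+t\,du)\|_E\lesssim e^{-c\dist(E,F)/t}(\|g\|_2+\|u\|_2).$$
\end{lemma}

\begin{proof}
It suffices to treat the resolvent. The operator $\Xi\,td=t\Xi D_A\cP'$ is uniformly bounded. Let $\chi=-(c/t)\dist(\cdot,E)$. Then $e^\chi D_Ae^{-\chi}=D_A+V$ with $\|zV\|\lesssim c$. For small $c$ the operators
$$e^\chi\Xi e^{-\chi}=(1+z\Xi V)^{-1}\Xi,\qquad e^\chi\,\Xi\,td\,e^{-\chi}=(1+z\Xi V)^{-1}\Xi\,t(d-d\chi\wedge)$$
are thus uniformly bounded, which gives the estimate.
\end{proof}

\section{Perturbed Hodge-Dirac operators on admissible manifolds}

\begin{theorem}\label{thm:main}
Let $M$ be admissible. Then
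$$\int_0^\infty\|\Theta_tf\|_2^2\,\frac{dt}t\approx\|f\|_2^2\qquad\text{for all }f\in\Ran(D_A).$$
For every $\mu\in(\omega,\pi/2)$, the operator $D_A$ has a bounded holomorphic functional calculus on $S_\mu$. Moreover $\Dom\bigl(\sqrt{D_A^2}\bigr)=\Dom(d)\cap\Dom(\delta A)$, and
$$\bigl\|\sqrt{D_A^2}\,u\bigr\|_2\approx\|du\|_2+\|\delta Au\|_2.$$
\end{theorem}

The proof rests on two intermediate results, Propositions~\ref{prop:approx} and~\ref{prop:carl}. We first set up the quantities which appear in them.

\subsection{Cubes and weak norms}

Fix a system of Christ cubes \cite{Ch}, with $M$ as its top cube. The side length $\ell(Q)$ decreases by a fixed factor $\varrho\le1/2$ from one generation to the next, and $\ell(M)\approx1$. We have $B(x_Q,c\ell(Q))\subset Q\subset B(x_Q,\ell(Q))$, and for some $\theta\in(0,1]$,
\begin{equation}\label{thin}
|\{x\in Q:\dist(x,M\setminus Q)\le\eta\ell(Q)\}|\lesssim\eta^\theta|Q|\qquad(0<\eta<1).
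\end{equation}
Let $Q^{(k)}$ be the $k$-th ancestor of $Q$. The balls $B_Q=B(x_Q,2\ell(Q))$ increase along ancestors.

A sequence $\alpha_Q\ge0$ is {\tt Carleson} if $\sum_{Q\subset R}\alpha_Q\lesssim|R|$ for all cubes $R$. A family of cubes is Carleson if the sequence of its measures is. Put
$$m_Q(f)=\sup_{B\supset Q}\Bigl(\fint_B|f|^{p_0}\Bigr)^{1/p_0},$$
the supremum being over balls. Let $\mathcal M$ be the uncentred maximal operator. Since $p_0<2$, Carleson's lemma gives
\begin{equation}\label{embed}
\sum_{Q\subset R}\alpha_Qm_Q(f)^2\lesssim\int_R(\mathcal M|f|^{p_0})^{2/p_0}\lesssim\|f\|_2^2
\end{equation}
for every Carleson sequence.

Fix an even Schwartz function $\zeta$ with $\zeta(0)=1$ and $\operatorname{supp}\hat\zeta\subset[-1,1]$, and put $\tilde\zeta(z)=(1-\zeta(z))/z$. Both $\zeta(tD)$ and $\tilde\zeta(tD)$ enlarge supports by at most $t$. If $w$ is closed, then $\zeta(tD)w$ is closed and
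\begin{equation}\label{zeta}
w-\zeta(tD)w=t\,d\tilde\zeta(tD)w.
\end{equation}
For a cube $Q$ with $\ell=\ell(Q)$, define the seminorms
\begin{align*}
[w]_Q&=\inf\bigl\{\ell^{-1}\|u\|_{B_Q}+\|g\|_{B_Q}:u\in\Dom(d),\ w=du+g\text{ on }B_Q\bigr\},\\
a_Q(w)&=\|\tilde\zeta(\ell D/4)w\|_{B_Q},\qquad\qquad
\beta_Q(w)=\Bigl(\int_{\varrho\ell}^{\ell}\|\Theta_tw\|_Q^2\,\frac{dt}t\Bigr)^{1/2},\\
o_Q(u)&=|Q|^{-1/2}\sup_\psi\Bigl|\int(u-\langle u\rangle_Q)\psi\Bigr|.
\end{align*}
In the last line $u$ is a scalar or vector valued function. The supremum is over $\psi$ vanishing outside $2B_Q$ with $|\psi|\le1$ and $\Lip\psi\le1/\ell$. Note that $[w]_Q\le\varrho^{-k}[w]_{Q^{(k)}}$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item If $f$ is closed, then $[f]_Q\lesssim|Q|^{1/2}m_Q(f)$.
\item $\beta_Q(w)\lesssim\sum_{k\ge0}\varrho^{k(n+2)}[w]_{Q^{(k)}}$.
\item $\sum_{Q\subset R}a_Q(w)^2\lesssim\|w\|_{2B_R}^2$ and $\sum_{Q\subset R}o_Q(u)^2\lesssim\|u\|_{2B_R}^2$.
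\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $f=dK_jf+S_jf$ with $r_j\approx\ell(Q)$, and use \eqref{young} with $p=p_0$ and $q=2$.

(ii) Take a partition of unity $(\chi_k)$ with $\Lip\chi_k\lesssim1/\ell(Q)$ and $\chi_k$ supported in $B_{Q^{(k)}}$. We can arrange that, for $k\ge1$, $\chi_k$ vanishes within distance $\ell(Q^{(k-1)})/2$ of $Q$. If $w=du+g$ on $B_{Q^{(k)}}$, then $\chi_kw=d(\chi_ku)-d\chi_k\wedge u+\chi_kg$. Lemma~\ref{lem:od} gives $\beta_Q(\chi_kw)\lesssim e^{-c\varrho^{-k}}\varrho^{-k}[w]_{Q^{(k)}}$. Now sum over $k$.

(iii) The first estimate follows from finite propagation and the spectral theorem, because $|\tilde\zeta(z)|\lesssim\min(|z|,|z|^{-1})$ on $\R$.

For the second, choose test functions $\psi_Q$ and put
$$b_Q=|Q|^{-1/2}\Bigl(\psi_Q-\frac{1_Q}{|Q|}\int\psi_Q\Bigr).$$
These have mean zero. Let $\ell(Q')\le\ell(Q)$ and suppose that the supports meet. Then $|\langle b_Q,b_{Q'}\rangle|\lesssim(|Q'|/|Q|)^{1/2}$. There is an extra factor $\ell(Q')/\ell(Q)$ unless $2B_{Q'}$ meets both $Q$ and its complement. By \eqref{thin} and Schur's test with the weights $|Q|^{1/2}\ell(Q)^{-\theta/2}$, the Gram matrix of $(b_Q)$ is bounded on $\ell^2$. This proves the claim.
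\end{proof}

\subsection{Substitutes for constant forms}

We use the theorem of G.\,C.~David \cite[Theorem~1.1 and its application to uniform rectifiability]{Da}, in the following form.
\begin{quote}
\emph{Let $M$ be a closed oriented topological $n$-manifold satisfying \eqref{AR} and \eqref{LC}. There is $L=L(n,C_0)$ such that every ball $B$ contains a measurable set $E$, with $|E|\ge|B|/L$, which admits an $L$-bilipschitz embedding into $\R^n$.}
\end{quote}
Every cube $R_0$ thus contains such a set $E$ with $|E|\gtrsim|R_0|$. Extend the embedding to a map $\varphi:M\to\R^n$ with $\Lip\varphi\lesssim1$. The {\tt tree} with top $R_0$ is
$$\cT=\{Q\subset R_0:Q\cap E\ne\emptyset\}.$$
Start with $R_0=M$, and repeat the construction in each maximal subcube of $R_0$ which misses $E$. This partitions all cubes into trees. The tops form a Carleson family, since each step removes a fixed proportion of the measure.

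Fix one tree $\cT$, with its $E$ and $\varphi$. For $\xi$ in the exterior algebra $\Lambda$ of $\mathbb C^n$, let $e_\xi=\varphi^*\xi$. This is a closed Lipschitz form with $|e_\xi|\lesssim|\xi|$. Define a real function $J$, and for each form $w$ a $\Lambda$-valued function $\Phi(w)$, by
$$d\varphi_1\wedge\dots\wedge d\varphi_n=J\operatorname{vol},\qquad
\langle\Phi(w),\xi\rangle\operatorname{vol}=\text{the degree $n$ part of }w\wedge e_{\star\bar\xi}.$$
Then $|\Phi(w)|\lesssim|w|$ and $\Phi(e_\xi)=J\xi$.

If a Lipschitz function $\psi$ vanishes outside $B_Q$, integration by parts gives
\begin{equation}\label{ibp}
\Bigl|\int\psi\,\Phi(w)\Bigr|\lesssim\bigl(\|\psi\|_\infty+\ell(Q)\Lip\psi\bigr)|Q|^{1/2}[w]_Q.
\end{equation}
Take $\psi=\min\{1,\dist(\cdot,M\setminus Q)/(\eta\ell(Q))\}$, and estimate the boundary layer by \eqref{thin} and H\"older's inequality. With $\theta'=\theta/p_0'$ we obtain
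\begin{equation}\label{mean}
|\langle\Phi(w)\rangle_Q|\lesssim\eta^{-1}|Q|^{-1/2}[w]_Q+\eta^{\theta'}m_Q(w)\qquad(0<\eta<1).
\end{equation}

Let $\varepsilon>0$ be small, and put $\varepsilon'=\varepsilon^{n+3}$. Until $\varepsilon$ is fixed in the proof of Proposition~\ref{prop:approx}, implicit constants do not depend on it unless we say so. Call $Q\in\cT$ {\tt good} if
$$\dist(x,E)\le\varepsilon'\ell(Q)\ \text{ for all }x\in2B_Q,\qquad\text{and}\qquad o_Q(J)\le\varepsilon'|Q|^{1/2}.$$
The other cubes of $\cT$ are {\tt bad}.

The bad cubes form a Carleson family, with constant depending on $\varepsilon$. For the second condition this is Lemma~\ref{lem:basic}(iii). If $Q$ fails the first, then $3B_Q$ contains a ball of radius $\varepsilon'\ell(Q)/2$ on which $\varepsilon'\ell(Q)/2\le\dist(\cdot,E)\lesssim\ell(Q)$. These balls have overlap bounded in terms of $\varepsilon$.

\begin{lemma}\label{lem:frame}
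If $\varepsilon$ is small and $Q$ is good, then
$$|\langle J\rangle_Q|\ge\kappa_0\gtrsim1,\qquad[e_\xi]_Q\gtrsim|Q|^{1/2}|\xi|.$$
Moreover, every closed form $h$ satisfies
\begin{equation}\label{frame}
\inf_\xi[h-e_\xi]_Q\lesssim\varepsilon\|h\|_{2B_Q}+\varepsilon^{-n-2}o_Q(\Phi(h)).
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell=\ell(Q)$, and choose $r=r_j\in(\varepsilon\ell/2,\varepsilon\ell]$. For small $\varepsilon$ we have $j\ge j_0$ and $C_1r\le\ell$. Let $w$ be closed, let $x\in B_Q$, and let $g=g_0\,dg_1\wedge\dots\wedge dg_m$ be elementary at scale $r$ near $x$.

For $i\ge1$, extend $g_i\circ(\varphi|_E)^{-1}$ to a Lipschitz function on $\R^n$ and mollify it at scale $\varepsilon r$. Since $Q$ is good, the resulting function $G_i$ satisfies
$$|\nabla G_i|\lesssim1,\qquad|\nabla^2G_i|\lesssim(\varepsilon r)^{-1},\qquad|g_i-G_i\circ\varphi|\lesssim\varepsilon r\ \text{ on }2B_Q.$$
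Replace the $g_i$ by $G_i\circ\varphi$, one at a time. Each replacement changes $g$ by $g_0\,dq\wedge\alpha$, where $q=g_i-G_i\circ\varphi$ and $\alpha$ is a closed Lipschitz form with $|\alpha|\lesssim1$. Since $w$ is closed,
$$\Bigl|\int w\wedge g_0\,dq\wedge\alpha\Bigr|=\Bigl|\int w\wedge q\,dg_0\wedge\alpha\Bigr|\lesssim\varepsilon\int_{B(x,C_1r)}|w|.$$

After all replacements, $g$ has become $\sum_I\psi_I\,d\varphi_I$. Here $\psi_I$ is supported in $B(x,C_1r)$, with $|\psi_I|\lesssim1$ and $\Lip\psi_I\lesssim\varepsilon^{-2}/\ell$. Up to sign, $\int w\wedge\psi_I\,d\varphi_I$ is a component of $\int\psi_I\Phi(w)$. Hence \eqref{Sj} yields, for $x\in B_Q$,
\begin{equation}\label{point}
|S_jw(x)|\lesssim\varepsilon\fint_{B(x,C_1r)}|w|+|\langle\Phi(w)\rangle_Q|+\varepsilon^{-n-2}|Q|^{-1/2}o_Q(\Phi(w)).
\end{equation}

Take first $w=1$. Then \eqref{point} reads $1\lesssim\varepsilon+|\langle J\rangle_Q|$, which is the first assertion. Next let $\psi\ge0$ be a bump function on $B_Q$ with $\int\psi\approx|Q|$. Then $|\int\psi J|\gtrsim|Q|$, and \eqref{ibp} gives the second assertion.

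Finally take $w=h-e_\xi$ with $\xi=\langle\Phi(h)\rangle_Q/\langle J\rangle_Q$. Then $\langle\Phi(w)\rangle_Q=0$ and $|Q|^{1/2}|\xi|\lesssim\|h\|_Q$. It follows that
$$o_Q(\Phi(w))\lesssim o_Q(\Phi(h))+\varepsilon'\|h\|_Q.$$
Write $w=dK_jw+S_jw$. We have $\ell^{-1}\|K_jw\|_{B_Q}\lesssim\varepsilon\|w\|_{2B_Q}$ by \eqref{young}, and $\|S_jw\|_{B_Q}$ is controlled by \eqref{point}. This gives \eqref{frame}.
\end{proof}

\subsection{Approximation of closed forms}

Let $f$ be closed. For a good cube $Q\in\cT$, let $c_Q=c_Q(f)\in\Lambda$ minimise $\xi\mapsto[f-e_\xi]_Q$. For every other cube, put $c_Q=0$. Define
$$Y_Q=Y_Q(f)=[f-e_{c_Q}]_Q.$$
By Lemmas~\ref{lem:basic}(i) and~\ref{lem:frame},
\begin{equation}\label{cQ}
|c_Q|\lesssim m_Q(f),\qquad Y_Q\le[f]_Q\lesssim|Q|^{1/2}m_Q(f).
\end{equation}
For $Q\in\cT$, put
$$\alpha_Q=\sup_{|\xi|=1}a_Q(e_\xi)^2+|Q|\,1_{\{Q\text{ bad}\}}.$$
This sequence is Carleson, by Lemma~\ref{lem:basic}(iii). For $R\in\cT$, write $\cT_R=\{Q\in\cT:Q\subset R\}$.

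\begin{proposition}\label{prop:approx}
The number $\varepsilon$ can be fixed, depending only on $n$ and $C_0$, so that for all closed $f$ and all $R\in\cT$,
$$\sum_{Q\in\cT_R}\bigl(Y_Q^2+\beta_Q(f-e_{c_Q})^2\bigr)\lesssim\mathcal E:=|R|\,m_R(f)^2+\sum_{Q\in\cT_R}\bigl(a_Q(f)^2+\alpha_Qm_Q(f)^2\bigr).$$
\end{proposition}

\begin{proof}
{\tt Step 1:} \emph{A gain over many generations.}
Fix $Q\in\cT_R$, and put
$$w=f-e_{c_Q},\qquad t=\ell(Q)/4,\qquad h=\zeta(tD)w,\qquad B'=B(x_Q,3\ell(Q)/2).$$
Let $\chi$ be a cut-off function supported in $B_Q$, equal to $1$ on $B(x_Q,7\ell(Q)/4)$, with $\Lip\chi\lesssim1/t$. If $w=du+g$ on $B_Q$, then finite propagation gives
$$h=\zeta(tD)\bigl(d(\chi u)-d\chi\wedge u+\chi g\bigr)\quad\text{on }B'.$$
Since $\|\zeta(tD)d\|\lesssim1/t$, it follows that $\|h\|_{B'}\lesssim Y_Q$.

Let $K\ge1$. Let $\mathcal G(Q)$ consist of the good cubes $Q'\in\cT$ with $Q'^{(k)}=Q$ for some $k$ with $3\le k\le K+2$. For these cubes, $2B_{Q'}\subset B'$ and
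$$Y_{Q'}\le\inf_\xi[h-e_\xi]_{Q'}+[w-h]_{Q'}.$$
Apply \eqref{frame} to the first term and \eqref{zeta} to the second. The balls $2B_{Q'}$ have bounded overlap in each of the $K$ generations. The terms $o_{Q'}(\Phi(h))^2$ can be summed over all generations at once, by Lemma~\ref{lem:basic}(iii) applied to $1_{B'}\Phi(h)$. Therefore
\begin{equation}\label{gain}
\sum_{Q'\in\mathcal G(Q)}Y_{Q'}^2\le C\bigl(K\varepsilon^2+\varepsilon^{-2n-4}\bigr)Y_Q^2+C_K\bigl(a_Q(f)^2+\alpha_Qm_Q(f)^2\bigr),
\end{equation}
where $C$ is independent of $\varepsilon$ and $K$. Fix $\varepsilon$, and then $K$, so that $C(K\varepsilon^2+\varepsilon^{-2n-4})\le K/2$.

\smallskip\noindent
{\tt Step 2:} \emph{Absorption.}
Sum \eqref{gain} over the cubes $Q\in\cT_R$ down to some fixed generation. Every good cube in this range which lies at least $K+2$ generations below $R$ appears $K$ times on the left. The cubes in the first $K+2$ generations contribute $\lesssim[f]_R^2\lesssim\mathcal E$. The bad cubes contribute $\lesssim\mathcal E$, by \eqref{cQ}. Hence
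$$K\sum Y_Q^2\le\tfrac K2\sum Y_Q^2+C\mathcal E,$$
and the sums are finite. Letting the last generation tend to infinity, we get $\sum_{\cT_R}Y_Q^2\lesssim\mathcal E$.

\smallskip\noindent
{\tt Step 3:} \emph{The terms $\beta_Q$.}
If $Q$ is bad, Lemma~\ref{lem:basic} gives $\beta_Q(f)\lesssim|Q|^{1/2}m_Q(f)$, as required. If $Q$ is good, Lemma~\ref{lem:frame} gives
$$|Q|^{1/2}|c_Q-c_{Q^{(k)}}|\lesssim[e_{c_Q}-e_{c_{Q^{(k)}}}]_Q\le Y_Q+\varrho^{-k}Y_{Q^{(k)}}.$$
Thus $[f-e_{c_Q}]_{Q^{(k)}}\lesssim\varrho^{-k(n/2+1)}(Y_Q+Y_{Q^{(k)}})$, and Lemma~\ref{lem:basic}(ii) yields
$$\beta_Q(f-e_{c_Q})\lesssim\sum_{k\ge0}\varrho^{k(n/2+1)}(Y_Q+Y_{Q^{(k)}}).$$
A cube has $\lesssim\varrho^{-kn}$ descendants in the $k$-th generation. The terms with $Q^{(k)}\subset R$ are therefore controlled in $\ell^2$ by Step 2.

If $Q^{(k)}$ strictly contains $R$, then $Y_{Q^{(k)}}\lesssim\varrho^{-kn/2}|Q|^{1/2}m_R(f)$ by \eqref{cQ}. The sum of these terms is $\lesssim(\ell(Q)/\ell(R))|Q|^{1/2}m_R(f)$. Squaring and summing over $Q$ gives $\lesssim|R|m_R(f)^2$.
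\end{proof}

\subsection{The Carleson estimate}

For a good cube $Q\in\cT$, put $\gamma_Q=\sup_{|\xi|=1}\beta_Q(e_\xi)$. For all other cubes put $\gamma_Q=0$. Lemma~\ref{lem:od} shows that $\gamma_Q\lesssim|Q|^{1/2}$.

\begin{proposition}\label{prop:carl}
The sequence $(\gamma_Q^2)$ is Carleson.
\end{proposition}

\begin{proof}
We adapt the sector decomposition and the stopping time of \cite{AHLMT}. The function $\xi\mapsto\beta_Q(e_\xi)^2$ is a Hermitian form on $\Lambda$. If $\xi_Q$ is a unit eigenvector for its largest eigenvalue, then
\begin{equation}\label{eigv}
\beta_Q(e_c)\ge\gamma_Q|\langle c,\xi_Q\rangle|\qquad(c\in\Lambda).
\end{equation}
Let $\nu>0$ be small, to be chosen below. By compactness of the unit sphere, it suffices to treat the family $\mathcal S$ of good cubes with $|\xi_Q-\xi_0|\le\nu$, for a fixed unit vector $\xi_0$. Let $R\in\cT$ be good.

\smallskip\noindent
{\tt Step 1:} \emph{The test form.}
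Put $e=e_{\xi_0}$, $\tau=\varepsilon_1\ell(R)$ and $b=P_\tau e$, where $0<\varepsilon_1<1$. By \eqref{PT}, $b$ is closed and $e-b=\tau\,d\Theta_\tau e$. Since $e$ is bounded, Lemma~\ref{lem:od} gives
$$\int_{B(x,r)}|b|^2+|\Theta_\tau e|^2\lesssim r^n\qquad(r\ge\tau).$$
Consequently, uniformly in $\varepsilon_1$,
\begin{equation}\label{test}
m_R(b)\lesssim1,\qquad\int_R(\mathcal M|b|^{p_0})^{2/p_0}\lesssim|R|,\qquad[b-e]_R\lesssim\varepsilon_1|R|^{1/2}.
\end{equation}
By \eqref{mean}, we can fix $\varepsilon_1$ so that $|\langle\Phi(b)\rangle_R-\langle J\rangle_R\xi_0|\le\kappa_0/2$.

Next, $\Theta_tb=(t/\tau)P_t\Theta_\tau e$, so Lemma~\ref{lem:od} gives $\sum_{Q\subset R}\beta_Q(b)^2\lesssim|R|$. Write $c_Q=c_Q(b)$ and $Y_Q=Y_Q(b)$. Proposition~\ref{prop:approx}, Lemma~\ref{lem:basic}(iii), \eqref{embed} and \eqref{test} now yield
\begin{equation}\label{testsum}
\sum_{Q\in\cT_R}\bigl(Y_Q^2+\beta_Q(e_{c_Q})^2\bigr)\lesssim|R|.
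\end{equation}

\smallskip\noindent
{\tt Step 2:} \emph{Stopping cubes.}
Let $u=\operatorname{sgn}(\langle J\rangle_R)\operatorname{Re}\langle\Phi(b),\xi_0\rangle$. Then $\langle u\rangle_R\ge\kappa_0/2$ and $\langle u^2\rangle_R\lesssim1$. Let $F$ be the union of the maximal subcubes of $R$ with $\langle u\rangle_Q<\kappa_0/4$. Then $\int_{R\setminus F}u\ge\kappa_0|R|/4$. By the Cauchy--Schwarz inequality, $|R\setminus F|\ge2\delta_0|R|$ with $\delta_0\gtrsim1$.

By \eqref{test}, there is $C_3\lesssim1$ such that the subcubes with $m_Q(b)>C_3$ cover a set of measure at most $\delta_0|R|$. Let $R_i$ be the maximal subcubes of either kind. Then $\sum|R_i|\le(1-\delta_0)|R|$.

\smallskip\noindent
{\tt Step 3:} \emph{The remaining cubes.}
Let $Q\in\mathcal S$ be contained in $R$ but in no $R_i$. Then $\langle u\rangle_Q\ge\kappa_0/4$, $m_Q(b)\le C_3$ and $|c_Q|\lesssim1$.

Suppose that $Y_Q\le\nu|Q|^{1/2}$. By \eqref{mean},
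$$|\langle\Phi(b)\rangle_Q-\langle J\rangle_Qc_Q|\lesssim\eta^{-1}\nu+\eta^{\theta'}.$$
Choose $\eta$, and then $\nu$, so that the left side is at most $\kappa_0/8$. Since $|J|\lesssim1$, we obtain $|\langle c_Q,\xi_0\rangle|\gtrsim1$. After decreasing $\nu$, we also have $|\langle c_Q,\xi_Q\rangle|\gtrsim1$. Then \eqref{eigv} gives $\gamma_Q\lesssim\beta_Q(e_{c_Q})$.

If instead $Y_Q>\nu|Q|^{1/2}$, then $\gamma_Q\lesssim Y_Q/\nu$. By \eqref{testsum}, the sum of $\gamma_Q^2$ over all cubes considered in this step is $\lesssim|R|$.

Repeat the argument in the maximal good subcubes of the $R_i$. The measures decrease geometrically, so $\sum_{Q\in\mathcal S,\,Q\subset R}\gamma_Q^2\lesssim|R|$. For an arbitrary cube $R$, apply this to its maximal good subcubes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f\in\Ran(d)$. Since $f=dTf$, Lemma~\ref{lem:od} gives $\|\Theta_tf\|_2\lesssim\|f\|_2/t$. This controls the integral over $t\ge\ell(M)$. The rest of the integral equals $\sum_Q\beta_Q(f)^2$.

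In each tree, \eqref{cQ} gives
$$\beta_Q(f)\lesssim\beta_Q(f-e_{c_Q})+\gamma_Qm_Q(f).$$
Apply Proposition~\ref{prop:approx} to each tree, with $R$ its top, and add. We obtain
$$\sum_Q\beta_Q(f)^2\lesssim\sum_Qa_Q(f)^2+\sum_Q\bigl(\alpha_Q+\gamma_Q^2+|Q|\,1_{\{Q\text{ is a top}\}}\bigr)m_Q(f)^2,$$
where $\alpha_Q$ and $\gamma_Q$ now refer to the tree containing $Q$. The sequence in brackets is Carleson on each tree, and the tops form a Carleson family. The whole sequence is therefore Carleson. By Lemma~\ref{lem:basic}(iii) and \eqref{embed}, the right side is $\lesssim\|f\|_2^2$.

This proves \eqref{upper} on $\Ran(d)$. By Remark~\ref{rem:sym} and the Hodge decomposition, \eqref{upper} holds on all of $L^2$, for both $D_A$ and $D_A^*$. McIntosh's theorem gives the remaining assertions, since $\|D_Au\|_2\approx\|du\|_2+\|\delta Au\|_2$.
\end{proof}

\section{Hodge decomposition and functional calculus in $L^p$}

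\begin{theorem}\label{thm:Lp}
Let $M$ be admissible. There is $q>2$, depending only on $n$, $C_0$, $\kappa$ and $\|A\|_\infty$, such that the following holds for $q'<p<q$. The Hodge projections $\cP$ and $\cP'$ are bounded in $L^p$. Moreover
$$\|F(D_A)u\|_p\le C_{p,\mu}\|F\|_\infty\|u\|_p$$
for every bounded holomorphic $F$ on the interior of $S_\mu$, where $\mu>\omega$.
\end{theorem}

\begin{proof}
By duality and Remark~\ref{rem:sym}, it suffices to consider $p\ge2$.

\smallskip\noindent
{\tt Step 1:} \emph{The projections.}
Let $f$ be closed, and suppose that $\langle A(f-g),du\rangle=0$ for all $u\in\Dom(d)$. Let $B$ be a ball of radius about $r_j$, and let $\chi$ be a cut-off function between $B$ and $2B$. Take $u=\chi^2K_jf$, for which
$$du=\chi^2(f-S_jf)+2\chi\,d\chi\wedge K_jf.$$
Accretivity and \eqref{young} give
$$\fint_B|f|^2\lesssim\Bigl(\fint_{CB}|f|^{p_0}\Bigr)^{2/p_0}+\fint_{CB}|g|^2.$$
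By Gehring's lemma on doubling spaces \cite{ZG}, such an inequality implies $\|f\|_q\lesssim\|f\|_2+\|g\|_q$ for some $q>2$. We may assume that $a:=n(\frac12-\frac1q)<1$.

Taking $f=\cP g$ shows that $\cP$ is bounded in $L^q$, and hence in $L^p$ for $2\le p\le q$. By Remark~\ref{rem:sym}, so is $\cP'$. Taking $g=0$ shows that $\|f\|_q\lesssim\|f\|_2$ for $f\in\Nul(D_A)$.

\smallskip\noindent
{\tt Step 2:} \emph{A Sobolev inequality.}
Let $u\in\Dom(D_A)$. By \eqref{hom}, $\cP'u=\cP'(K_jdu+S_ju)$. We estimate this in $L^q$ by Step 1 and \eqref{young}. Treating $\cP u$ by symmetry, we obtain
$$\|u\|_q\lesssim t^{-a}\bigl(\|u\|_2+t\|D_Au\|_2\bigr)\qquad(0<t\lesssim1).$$
Thus $R_t=(1+itD_A)^{-1}$ maps $L^2$ to $L^q$ with norm $\lesssim t^{-a}$. By interpolation with Lemma~\ref{lem:od}, $R_t$ and its powers satisfy exponential off-diagonal bounds from $L^2$ to $L^s$, for each $s\in(2,q)$.

\smallskip\noindent
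{\tt Step 3:} \emph{Extrapolation.}
Let $\|F\|_\infty\le1$, and assume first that $F(z)=O(|z|/(1+|z|^2))$. Put $V=F(D_A)$. By Theorem~\ref{thm:main}, $\|V\|_{2\to2}\lesssim1$, and by Step 2, $V$ maps $L^2$ into $L^q$. Fix an integer $m>n/2$ and put $A_t=1-(1-R_t)^m$.

The Cauchy integral formula and Lemma~\ref{lem:od} show that, between two sets at distance $\rho\ge t$, the $L^2$ norm of $V(1-A_t)$ is
$$\lesssim\int_0^\infty\min(1,(t\sigma)^m)e^{-c\sigma\rho}\,\frac{d\sigma}\sigma\lesssim(t/\rho)^m.$$
Hence, for a ball $B$ of radius $t$ and $x\in B$,
$$\fint_B|V(1-A_t)u|^2\lesssim\mathcal M(|u|^2)(x),\qquad\Bigl(\fint_B|VA_tu|^s\Bigr)^{2/s}\lesssim\mathcal M(|Vu|^2)(x).$$
The second estimate follows from Step 2, because $A_t$ commutes with $V$. By \cite[Theorem~2.1]{ACDH}, these two estimates and $L^2$ boundedness imply that $V$ is bounded in $L^p$ for $2<p<s$, with a bound depending only on their constants. A general $F$ is reached by bounded approximation and Fatou's lemma.
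\end{proof}

\section{Hodge-Laplacian and Maxwell operators}

\begin{corollary}\label{cor:eig}
Let $M$ be admissible, of any diameter. The Hodge-Laplacian $D^2$ has discrete spectrum. Its positive eigenvalues, over all degrees and counted with multiplicity, satisfy
$$\lambda_m\ge c(n,C_0)\,m^{2/n}(\diam M)^{-2}\qquad(m\ge1).$$
In particular, $\lambda_m\ge c(n,v,D_0)\,m^{2/n}$ on every closed connected Riemannian $n$-manifold with $\sec\ge-1$, $\operatorname{vol}\ge v$ and $\diam\le D_0$.
\end{corollary}

\begin{proof}
Let $\diam M=1$. The parts of $D^2$ in $\Ran(d)$ and $\Ran(\delta)$ are unitarily equivalent, so we consider $f\in\Ran(d)\cap\Dom(\delta)$. We have
$$\|f\|_2^2=\langle Tf,\delta f\rangle\lesssim\|f\|_2\|\delta f\|_2,$$
which bounds $\lambda_1$ from below. If in addition $S_jf=0$, then $f=dK_jf$, and in the same way $\|f\|_2\lesssim r_j\|\delta f\|_2$. The condition $S_jf=0$ has codimension $\lesssim r_j^{-n}$. The min-max principle now gives both the discreteness and the estimate.

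The last assertion follows from Example~\ref{ex:sec}. If the manifold is not orientable, apply it to the oriented double cover.
\end{proof}

\begin{corollary}\label{cor:kato}
Let $M$ be admissible, and let $A$ be a bounded accretive coefficient on $(k+1)$-forms. Then the operator $L=\delta Ad$ on $k$-forms satisfies $\Dom(\sqrt L)=\Dom(d)$ and $\|\sqrt L\,u\|_2\approx\|du\|_2$.
\end{corollary}

\begin{proof}
Extend $A$ by the identity in the other degrees. The orthogonal decomposition $\Nul(d)\oplus\Ran(\delta)$ of the space of $k$-forms reduces $L$. On the first summand $L=0$. On the second, $L=D_A^2$ and $D_A=d$. Now apply Theorem~\ref{thm:main}.
\end{proof}

On a domain $\Omega$, let $d$ and $\delta$ have their maximal domains, and put $\underline\delta=d^*$ and $\underline d=\delta^*$, as in \cite{MM18}.

\begin{corollary}\label{cor:dom}
Let $\Omega\subset\R^n$ be an admissible domain, for instance a bounded weakly Lipschitz domain or a quasiball. Then Theorems~\ref{thm:main} and~\ref{thm:Lp} hold for both
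$$d+A^{-1}\underline\delta A\qquad\text{and}\qquad\underline d+A^{-1}\delta A.$$
In particular, when $n=3$, the square root of the Maxwell operator $\operatorname{curl}A\operatorname{curl}$ has the same domain as its form, namely $H(\operatorname{curl},\Omega)$ or $H_0(\operatorname{curl},\Omega)$ according to the boundary condition.
\end{corollary}

\begin{proof}
Let $M$ be the double of $\Omega$, and let $\iota$ be the isometry which exchanges the two copies. Identify forms on $\Omega$ with $\iota$-invariant forms on $M$, and extend $A$ invariantly. We claim that $d$ on invariant forms corresponds to the maximal $d$ on $\Omega$.

One inclusion is clear. For the other, let $u,du\in L^2(\Omega)$, and let $g$ be a Lipschitz form on $M$. Since $\iota$ reverses orientation, testing the invariant extension of $u$ against $g$ amounts to testing $u$ against $g-\iota^*g$ on $\Omega$. This difference is a sum of terms $g_0\,dg_1\wedge\dots\wedge dg_m$ in which one real function $g_i$ vanishes on $\partial\Omega$. Replace that function by $\operatorname{sgn}(g_i)(|g_i|-\eta)_+$. The resulting forms have compact support in $\Omega$, so integration by parts is allowed. As $\eta\to0$, they and their derivatives converge boundedly and almost everywhere. This proves the claim.

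Taking adjoints, the part of $D_A$ in the invariant forms is $d+A^{-1}\underline\delta A$. This subspace reduces $D_A$, so both theorems apply. The second operator is similar to one of the first kind, as in Remark~\ref{rem:sym}. The last assertion follows as in Corollary~\ref{cor:kato}.
\end{proof}

\appendix
\section{Deferred proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:stokes}]
Let $G:M\to\R^n$ be Lipschitz. The set $G(M\setminus M_0)$ is null. By the area formula on $M_0$, almost every fibre of $G$ is finite and consists of points where $G$ is differentiable with non-zero Jacobian. The sum of the signs of these Jacobians is the degree of $G$, which is zero. Hence $\int dG_1\wedge\dots\wedge dG_n=0$, and the first assertion follows.

Suppose that $\lambda$ maps $M$ into the $n$-skeleton of $\Sigma$. The same computation over each open $n$-simplex $\sigma$ gives
$$\int W_\lambda c=\sum_\sigma c(\sigma)\deg_\sigma\lambda=\langle c,\lambda_*[M]\rangle.$$

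In general, $\lambda(M)$ is compact and has finite $n$-dimensional measure. It therefore misses an interior point of each simplex of dimension greater than $n$. Successive radial projections produce a partition $\lambda'$ with values in the $n$-skeleton, such that $\lambda'(x)$ lies in the smallest closed simplex containing $\lambda(x)$. The maps $\lambda$ and $\lambda'$ are homotopic. By \eqref{prism} and the first assertion, $\int W_\lambda c=\int W_{\lambda'}c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:top}]
By \eqref{LC}, a map of a sphere into a small ball extends to a map of the disc into the $C_0$-fold ball. Take $C_2$ large and argue by induction over skeleta. We obtain a continuous map $F$ from the $(n+1)$-skeleton of $\cR(Y,s/C_2)$ to $M$, which fixes $Y$ and sends each simplex to a set of diameter less than $s/2$. After ordering $Y$, the map $F$ sends each simplex to a singular simplex with the same vertices. Hence it induces a chain map $F_*$ and a cochain map $F^*$.

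\smallskip
(ii) Let $\tilde c=\pi^*c$. This is a cocycle on singular simplices of diameter less than $s/2$, and these simplices compute singular cohomology. It vanishes on those which are not contained in $B(x,2r)$. Thus it defines a class in $H^m_c(V)$, where $V=B(x,3r)$.

Let $V'=B(x,3C_0r)$. Poincar\'e duality identifies the map $H^m_c(V)\to H^m_c(V')$ with
$$H_{n-m}(V)\to H_{n-m}(V').$$
By \eqref{LC}, this map vanishes when $m<n$. When $m=n$, it kills every class of total weight zero, and the weight of our class is $\langle c,[M]\rangle=0$. In both cases $\tilde c$ is the coboundary of a cochain $\tilde b$ which vanishes on the simplices disjoint from $V'$.

Since $\pi$ fixes $Y$ and $\tilde c$ depends only on vertices, $F^*\tilde c=c$. Therefore $b=F^*\tilde b$ solves $\partial^*b=c$ on $\cR(Y,s/C_2)$, and it is supported in $B(x,C_2r)$.

It remains to bound $b$. With this condition on the support, $\partial^*b=c$ is a linear system with entries $0,\pm1$. Its size is controlled by the number of points of $Y\cap B(x,2C_2r)$. There are only finitely many matrices of this kind. As the system is solvable, it has a solution with $\|b\|_\infty\le C\|c\|_\infty$.

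\smallskip
(i) Let $u$ be a singular cocycle representing the orientation class in $H^n(M,M\setminus\{x\})$. Then $F^*u$ is a cocycle on $\cR(Y,s/C_2)$ supported in $B(x,s)$.

Let $\pi_*$ now be the chain map associated with $\cR(Y,s/C_2)$. Both $F_*\pi_*$ and the identity carry a sufficiently small singular simplex into a ball of radius $s$ around it. By \eqref{LC} and induction on the dimension, they are chain homotopic in degrees at most $n$, provided $C_2$ is large. Hence
$$\langle F^*u,[M]\rangle=\langle u,[M]\rangle=1.$$

The cocycles supported in $B(x,s)$ are the solutions of one of finitely many integer linear systems. They are therefore spanned by integer cocycles with entries bounded by $C$. One of these has a non-zero pairing with $[M]$, and this pairing is an integer. Dividing by it gives the required cocycle.
\end{proof}

\end{document}
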